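\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spn}{span}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\setlist{topsep=4pt,itemsep=2pt,parsep=0pt}

\title{Polynomial Congruences in Totally Unimodular Systems\\
and Strictly $\Delta$-Modular Integer Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

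\begin{abstract}
Fix a prime $p$ and a degree $d$. Given a totally unimodular system
$Tx\le b$ and an integer-valued polynomial $q$ of degree at most $d$, we
find an integer solution with $q(x)\not\equiv0\pmod p$, or report that none
exists, in deterministic polynomial time. A randomized variant minimizes a
linear objective with polynomially bounded coefficients. The even directed
cycle problem is a special case with $p=d=2$.

As an application, feasibility of strictly $\Delta$-modular integer programs
can be decided in deterministic polynomial time for every fixed prime power
$\Delta$. The previous polynomial-time algorithms known to us cover
$\Delta\le3$ and, with randomization, $\Delta=4$.
\end{abstract}

\section{Introduction}

The parity of a permutation is the parity of its number of inversions, which
is a quadratic polynomial in the entries of the permutation matrix. Chen,
Cui, Li, Miao, and Wang~\cite{CCL26} use this fact to evaluate the sum of the
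odd permutation monomials quickly in characteristic two. They thereby speed
up the algorithm of Bj\"orklund, Husfeldt, and Kaski~\cite{BHK22} for
shortest even directed cycles. From this viewpoint, the even cycle problem
asks for an integer solution of the assignment constraints that satisfies one
quadratic congruence. We study the general problem
\begin{equation}
  Tx\le b,\qquad x\in\Z^n,\qquad q(x)\not\equiv0\pmod p,
  \label{eq:problem}
\end{equation}
where $T$ is any totally unimodular matrix, $b$ is integral, $p$ is prime,
and $q$ is an integer-valued polynomial of bounded degree. A single condition
of this form expresses any fixed number of bounded-degree congruences modulo
a fixed power of $p$.

\begin{theorem}
\label{thm:feasible}
For every fixed prime $p$ and degree bound $d$, a deterministic
polynomial-time algorithm finds a solution of \eqref{eq:problem} or reports
that there is none.
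\end{theorem}

\begin{theorem}
\label{thm:optimal}
For every fixed $p$ and $d$, a randomized algorithm minimizes $c^\top x$ over
\eqref{eq:problem}, for $c\in\Z^n$, with high probability and in time
polynomial in the input length and $\|c\|_\infty$.
\end{theorem}

Our application concerns the conjecture that integer programs with bounded
subdeterminants can be solved in polynomial time. An integer matrix of full
column rank $n$ is \emph{strictly $\Delta$-modular} if all its $n\times n$
minors lie in $\{0,\pm\Delta\}$. Integer programs with such matrices amount
to totally unimodular systems with linear congruences. The case $\Delta=2$ is
the core of the bimodular algorithm of Artmann, Weismantel, and
Zenklusen~\cite{AWZ17}. Feasibility was later settled for $\Delta=3$ by
N\"agele, Santiago, and Zenklusen~\cite{NSZ22}, and for $\Delta=4$, with
randomization, by N\"agele, N\"obel, Santiago, and Zenklusen~\cite{NNSZ23}.
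We treat all prime powers.

\begin{theorem}
\label{thm:ip}
Fix a prime power $\Delta$. Given a strictly $\Delta$-modular matrix $A$ and
an integer vector $b$, one can find an integer solution of $Ax\le b$, or
report that there is none, in deterministic polynomial time. An integer
objective $c^\top x$ can be minimized, with high probability, in time
polynomial in the input length and in the largest absolute value of an
$n\times n$ minor of $A$ with the row $c^\top$ appended.
\end{theorem}

These results do not settle the full conjecture. They do not cover values of
$\Delta$ with two distinct prime factors, exponentially large objectives, or
matrices with nonzero maximal minors of different absolute values. The
exponent of the deterministic algorithm comes from a compactness argument,
and we give no explicit bound on it.

\subsection{Technical Overview}

\paragraph{Eliminating one side of a separation.}
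By Seymour's theorem, a large totally unimodular system describes potentials,
describes circulations, or splits into two sides that interact through at
most two linear forms. Near an optimum of the linear relaxation, these forms
have a bounded number of values. For each value we solve the smaller side and
store a short list of solutions. The stored solutions depend nonlinearly on
the interface, so a linear congruence does not remain linear. However, $q$
remains a sum of terms that each involve at most $d$ interfaces, no matter
how many sides are eliminated.

\paragraph{Potentials and circulations.}
It therefore suffices to handle nonlinear constraints in the two basic cases.
For potentials, inclusion--exclusion shows that an optimal solution is
determined by a bounded number of its coordinates. Circulations reduce to
bipartite perfect matchings. Weighting each matching by the value of the
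constraint gives a sum of polynomially many minors, as the inversion count
does in~\cite{CCL26}. A grid network accounts for the costs of the eliminated
sides.

\paragraph{Removing the randomness.}
We compute a point at which no small minor of the inverse matrix vanishes
accidentally, and prove that changing a bounded number of coordinates exposes
any nonzero sum of the above kind. Otherwise Ramsey's theorem yields an
infinite homogeneous matrix in which Schur complements preserve the ranks of
off-diagonal blocks. A count of transcendence degrees shows that they then
preserve all algebraic relations. This contradicts a corank bound inherited
from the counterexamples.

\subsection{Related Work}

\paragraph{Congruence constraints.}
Table~\ref{tab:results} lists the strongest earlier results that we know. The
use of Seymour's decomposition~\cite{Sey80} and the recursion on the smaller
side come from~\cite{AWZ17,NSZ22,NNSZ23}, and the proximity argument follows
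\cite{NSZ22}. Those algorithms keep the congruence linear after each
elimination; dropping this requirement is our main change. Our argument for
potentials adapts that of N\"agele, Sudakov, and Zenklusen~\cite{NSZ19} for
submodular minimization under congruences. Even directed cycles were first
detected in polynomial time through the structure theorem of Robertson,
Seymour, and Thomas~\cite{RST99} and McCuaig~\cite{McC04}, which we do not
use.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
$\Delta$ & Feasibility & Optimization & Reference\\
\midrule
$2$ & deterministic & deterministic & \cite{AWZ17}\\
$3$ & deterministic & --- & \cite{NSZ22}\\
$4$ & randomized & --- & \cite{NNSZ23}\\
any fixed prime power & deterministic & randomized, pseudopolynomial
  & \textbf{This work}\\
\bottomrule
\end{tabular}
\caption{Algorithms for strictly $\Delta$-modular integer programs. Running
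times are polynomial unless stated otherwise.}
\label{tab:results}
\end{table}

\paragraph{Algebraic methods.}
Random evaluation of determinants is the standard tool for constrained
matchings~\cite{MVV87}. Pant and Singh~\cite{PS26} combine it with a
quadratic sign formula to recognize Pfaffian graphs. Local changes of an
evaluation point go back to Geelen~\cite{Gee99}, and Aravind et
al.~\cite{ACG26} exploit that small principal minors determine all others
after a generic shift. Our use of Dickson's lemma is in the spirit of
Noetherianity up to symmetry~\cite{HS12}. Lists are shortened as in the
rank-based approach of~\cite{BCKN15}. The cost functions that arise are the
discrete convex functions of~\cite{Mur03} in dimension two, and our grid
network is modeled on the arrays of Danilov and Koshevoy~\cite{DK05}.

\subsection{Organization}
Section~\ref{sec:prelim} collects the background.
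Section~\ref{sec:matching} treats perfect matchings, and
Section~\ref{sec:basic} treats potentials and circulations.
Section~\ref{sec:decomposition} combines them and proves the three theorems.

\section{Preliminaries}
\label{sec:prelim}

The prime $p$ and the degree $d\ge1$ are fixed throughout.

\paragraph{Polynomials.}
The integer-valued polynomials of degree at most $d$ on $\Z^n$ are the
integer combinations of the products $\prod_i\binom{y_i}{k_i}$ with
$\sum_ik_i\le d$, and they are given in this basis. They are closed under
translation. Modulo $p$ they are periodic and form a vector space of
dimension $\binom{n+d}{d}$. For integer vectors $y,v_1,\ldots,v_r$, write
$v_J=\sum_{j\in J}v_j$. Since differences of order greater than $d$ vanish,
\begin{equation}
  q(y+v_1+\cdots+v_r)
  =\sum_{|I|\le d}\ \sum_{J\subseteq I}(-1)^{|I\setminus J|}q(y+v_J).
  \label{eq:newton}
\end{equation}
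In particular, if the left side is nonzero modulo $p$, then so is $q(y+v_J)$
for some $J$ with $|J|\le d$.

\paragraph{Unimodular systems.}
A \emph{system} is a finite set $E$ of nonzero, pairwise nonparallel rational
vectors whose coordinates in any basis chosen from $E$ lie in $\{0,\pm1\}$.
Its matroid is regular. A \emph{point} is a linear map $x\colon\spn E\to\Q$
that is integral on $E$. Given integer \emph{bounds} $l,u$, a point is
\emph{feasible} if $l(e)\le x(e)\le u(e)$ for all $e\in E$. The linear maps
within any integer bounds form a polytope whose vertices are points. We call
this polytope a \emph{cell} if $u(e)-l(e)\le1$ for all $e$.

A point is \emph{elementary} if its values on $E$ lie in $\{0,\pm1\}$ and its
zeros in $E$ span a hyperplane of $\spn E$. Every point $x$ is a
\emph{conformal} sum of elementary points, meaning that each nonzero value of
a summand on $E$ has the sign of the corresponding value of $x$. See
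\cite[Chapter~19]{Sch86} for background. A point is \emph{short} if it is a
sum of at most $d$ elementary points.

A \emph{socket} is a subset of $E$ that is empty, a single vector, or a
\emph{triangle}, that is, three vectors with $z_1\pm z_2\pm z_3=0$. The
points of a socket are its \emph{states}, and its cells are simplices.

\paragraph{Seymour's decomposition.}
A \emph{separation of order} $k\in\{0,1,2\}$ is a partition $(A,B)$ of $E$
with $\dim(\spn A\cap\spn B)=k$ and $|A|,|B|\ge2^k$.

\begin{theorem}[Seymour~\cite{Sey80}, Brylawski~\cite{Bry75}]
\label{thm:seymour}
Let $E$ be a system.
\begin{enumerate}[label=(\roman*)]
\item If $|E|>10$ and $E$ has no separation, then $E$ can be identified with
the arc set of a connected digraph so that its points are exactly the
differences of integer vertex potentials, or exactly the integer
circulations.
\item If $(A,B)$ is a separation of the smallest order $k$, then there is a
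set $Z$ of $2^k-1$ vectors such that $E\cup Z$ is a system, $Z$ is a socket
of it, and $\spn Z=\spn A\cap\spn B$.
\end{enumerate}
The digraph, or the sets $A,B,Z$, can be found in polynomial time.
\end{theorem}

In matroid terms, (i) says that an internally $4$-connected regular matroid
is graphic, cographic, or $R_{10}$. Part~(ii) says that the separation
induces a $(k+1)$-sum of regular matroids, whose generalized parallel
connection is again regular. Unique representability gives the vector form
above. See \cite[Chapters~9, 11, and~13]{Oxl11}, and
\cite[Chapter~20]{Sch86} for algorithms. The set $Z$ may meet $E$.

\paragraph{Tame functions.}
An integer function on the states of a socket within given bounds is
\emph{tame} if it extends to a convex function on the polytope of these
bounds that is affine on each cell.

\begin{lemma}
\label{lem:marginal}
Let $f$ be a sum of tame functions on sockets of a system $E$ with bounds,
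and let $Z$ be a socket. The states $\sigma$ of $Z$ that extend to feasible
points, if any, are exactly those within some integer bounds on $Z$. The
function $\sigma\mapsto\min\{f(x):x\text{ feasible},\ x|_Z=\sigma\}$ is tame,
and a minimizer can be found in polynomial time.
\end{lemma}

\begin{proof}
Let $\bar f$ be the sum of the convex extensions. It is affine on the cells
of $E$. Minimizing it over the possibly fractional $x$ with $x|_Z=\sigma$
defines a convex function $\bar g(\sigma)$. A minimizer is a convex
combination of the vertices of the smallest cell containing it. These are
feasible points, and their states are the vertices of the smallest cell of
$Z$ containing $\sigma$. Hence that cell lies in the domain of $\bar g$, and
$\bar g(\sigma)$ is at least the affine interpolation of the integer minima
at its vertices. Convexity gives the opposite inequality. The domain is a
convex union of cells in dimension at most two, so it is described by bounds
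on $Z$. Linear programming finds a minimizer, and for integral $\sigma$ any
vertex of its smallest cell is an integral minimizer.
\end{proof}

A tame function $f$ extends to all states so as to be tame within any bounds.
Indeed, put $g(\sigma)=\min_\tau\bigl(f(\tau)+K\|\sigma-\tau\|_1\bigr)$,
where $K=\max f-\min f$. For a single vector the claim is clear. For a
triangle it follows from Lemma~\ref{lem:marginal}, applied to the
circulations of $K_{3,3}$ in which the three vertices on one side have
incident flows $\sigma$, $-\tau$, and $\tau-\sigma$.

Up to signs, the states of a triangle are the triples $(i,j,-i-j)$. Two
adjacent triangular cells form a rhombus. Comparing values at its center
shows that the sum of $g$ at the ends of the common side is at most the sum
at the other two corners. Explicitly,
\begin{equation}
\begin{aligned}
 g(i+1,j)+g(i,j+1)&\le g(i,j)+g(i+1,j+1),\\
 g(i+1,j)+g(i+1,j+1)&\le g(i,j+1)+g(i+2,j),\\
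 g(i,j+1)+g(i+1,j+1)&\le g(i+1,j)+g(i,j+2).
\end{aligned}
\label{eq:rhombus}
\end{equation}

\paragraph{Fields.}
We write $H(X\mid Y)$ for the transcendence degree of $\F_p(X,Y)$ over
$\F_p(Y)$. We use the following standard facts in characteristic $p$
\cite[\S\S25--26]{Mat86}. An extension $K'/K$ is separable if a $p$-basis of
$K$ remains $p$-independent in $K'$, and then every derivation $K\to K'$
extends to $K'$. The derivations of a finitely generated extension over its
base form a space of dimension at least the transcendence degree. Equality
holds for separable extensions, and in particular over a perfect base.

\section{Perfect Matchings with a Polynomial Constraint}
\label{sec:matching}

\begin{proposition}
\label{prop:matching}
Fix $D$. Let $G$ be a bipartite graph, and let $q$ be a polynomial over
$\F_p$ of degree at most $D$ in the edge indicators.
\begin{enumerate}[label=(\alph*)]
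\item In deterministic polynomial time one can find a perfect matching $M$
with $q(M)\ne0$, or report that there is none.
\item Given integer edge weights, such a matching of minimum weight can be
found with high probability in pseudopolynomial time.
\end{enumerate}
\end{proposition}

We may assume that $G$ has a perfect matching and that $q$ is multilinear,
with coefficient $c_I$ on the edge set $I$. Let $A(x)$ be the $n\times n$
biadjacency matrix with an indeterminate $x_e$ for each edge. Put
\begin{equation}
  F(x)=\sum_M\sgn(M)\,q(M)\,x^M
      =\sum_{|I|\le D}c_I\,x^I\,\partial_I\det A(x),
  \label{eq:F}
\end{equation}
where $x^I=\prod_{e\in I}x_e$. The derivative $\partial_I\det A$ is zero
unless $I$ is a matching, in which case it is a signed minor. Thus $F$ can be
evaluated in polynomial time, and $F\ne0$ exactly when the required matching
exists.

\begin{proof}[Proof of Proposition~\ref{prop:matching}(b)]
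Add a constant to make the weights $w_e$ nonnegative. Substitute
$x_e=\xi_et^{w_e}$, with the $\xi_e$ random in a large extension of $\F_p$.
By the Schwartz--Zippel lemma, the lowest power of $t$ is the optimal weight
with high probability. Delete edges while this weight remains unchanged. The
surviving edges form an optimal matching.
\end{proof}

\subsection{Generic Assignments}

An assignment $a$ in a field of characteristic $p$ is \emph{$k$-generic} if
$A(a)$ is invertible and every minor of $A(x)^{-1}$ of order at most $k$ that
is nonzero as a rational function is nonzero at $a$.

\begin{proposition}
\label{prop:local}
There is $k=k(p,D)$ such that, whenever $a$ is $k$-generic and $F\ne0$, some
edge set $S$ with $|S|<k$ satisfies $F(a+\one_S)\ne0$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:matching}(a), assuming
Proposition~\ref{prop:local}]
By Jacobi's identity, we must make nonzero every minor of $A$ of order at
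least $n-k$ that is not identically zero. There are $N=n^{O(k)}$ of them. A
minor is nonzero exactly when the corresponding subgraph has a perfect
matching, whose indicator vector $b$ is then a nonzero assignment. Process
the minors in turn, replacing the current $a$ by $(1-\tau)a+\tau b$. At most
$nN$ values of $\tau$ annihilate the new minor or an earlier one, so a field
of polynomial size contains a suitable value. Now test all sets $S$ with
$|S|<k$. Edge deletion turns this decision procedure into a search.
\end{proof}

The rest of this section proves Proposition~\ref{prop:local}.

\subsection{A Limit of Counterexamples}

For a matrix $\Gamma$ with ordered index set, let $\Gamma_{R,L}$ be a
submatrix and put $\Gamma_T=\Gamma_{T,T}$. Let $\Gamma/U$ be the Schur
complement of $\Gamma_U$. Recall that
\begin{equation}
  (\Gamma/U)/U'=\Gamma/(U\cup U'),\qquad
  \bigl((\Gamma/U)_T\bigr)^{-1}=\bigl((\Gamma_{T\cup U})^{-1}\bigr)_T.
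  \label{eq:schur}
\end{equation}
For tuples $X,Y$, write $X\rightsquigarrow Y$ if every polynomial over $\F_p$
that vanishes at $X$ vanishes at $Y$. Write $X\equiv Y$ if the converse also
holds. If $X\rightsquigarrow Y$ and $H(Y)\ge H(X)$, then $X\equiv Y$.

A matrix $\Gamma$ indexed by $\Q$, over an algebraically closed field
$\Omega$ of characteristic $p$, is \emph{admissible} if there is a constant
$\kappa$ such that the following hold for all finite index sets.
\begin{enumerate}[label=(A\arabic*)]
\item $\Gamma_T$ is invertible, and $\Gamma_T\equiv\Gamma_{T'}$ whenever
$|T|=|T'|$.
\item $\Gamma_T\rightsquigarrow(\Gamma/u)_T$ for $u\notin T$.
\item $\rank(\Gamma/U)_{R,L}=\rank\Gamma_{R,L}$ for pairwise disjoint
$R,L,U$.
\item $\corank\bigl((\Gamma_T)^{-1}+Y\bigr)\le\kappa$ for every diagonal
matrix $Y$ over $\Omega$.
\end{enumerate}

\begin{lemma}
\label{lem:limit}
If Proposition~\ref{prop:local} fails, then an admissible matrix exists.
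\end{lemma}

\begin{proof}
Take a counterexample for $k$, and let $S$ be inclusion-minimal with
$F(a+\one_S)\ne0$. Since $F$ is multilinear, $S$ exists, and
$F(a+z)=cz^S$ with $c\ne0$ for $z$ supported on $S$. Moreover, $|S|\ge k$.
Write $A(a+z)=A(a)+PZQ$, where $Z=\diag(z_e)$ and the columns of $P$ and the
rows of $Q$ are unit vectors. Put $w_e=1/z_e$, $W=\diag(w_e)$, and
$C=QA(a)^{-1}P$. Consider
\[
  N(w)=\begin{pmatrix}A(a)&P\\-Q&W\end{pmatrix}.
\]
For a matching $I$, the minor $\partial_I\det A$ does not involve the
variables in $I$. Hence $w^{S\setminus I}\,\partial_I\det A(a+z)$ is, up to
sign, the minor of $N(w)$ obtained by deleting the ends of the edges in $I$
and the indices in $S\cap I$. At most $2D$ rows and $2D$ columns are deleted.
Also, $w^{S\cap I}(a+z)^I$ is a polynomial in $w$. Multiplying \eqref{eq:F}
by $w^S$ therefore expresses the constant $c$ as a combination of these
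minors with polynomial coefficients. Thus, for every value of $w$ in every
extension field, including values with zero coordinates,
\begin{equation}
  \corank(W+C)=\corank N(w)\le2D.
  \label{eq:corank}
\end{equation}

Now treat the $z_e$ as indeterminates, and put
\begin{equation}
  \Gamma=(W+C)^{-1}=Z-ZQA(a+z)^{-1}PZ,
  \label{eq:woodbury}
\end{equation}
using the Woodbury identity. All principal submatrices of $W+C$ are
invertible, and hence so are those of $\Gamma$. By \eqref{eq:schur},
$\Gamma/U$ is obtained from the right side of \eqref{eq:woodbury} by setting
$z_U=0$ and restricting to $S\setminus U$. This gives (A2). For disjoint
$R,L$, the rank of $(\Gamma/U)_{R,L}$ is that of a fixed submatrix of
$A(a+z)^{-1}$ at $z_U=0$. It lies between the rank of this submatrix at $a$
and its generic rank. These agree if $|R|\le k$, which gives (A3) for such
$R$. Finally, $(\Gamma_T)^{-1}+Y$ is a Schur complement of $W+C$ with $Y$
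added on $T$. So \eqref{eq:corank} gives (A4) with $\kappa=2D$.

Conditions (A1)--(A4) with $\kappa=2D$ form a set of first-order sentences
about an algebraically closed field with constants $\Gamma_{ij}$, for
$i,j\in\Q$. A finite subset mentions finitely many indices and polynomials.
Order $S$, and color its subsets by which of these polynomials vanish on the
corresponding submatrix. For large $k$, Ramsey's theorem gives a homogeneous
subset of the required size, and this satisfies the finitely many sentences.
The compactness theorem completes the proof.
\end{proof}

\subsection{Schur Complements Preserve All Relations}

We first eliminate an index that precedes all the others.

\begin{lemma}
\label{lem:saturation}
If an admissible matrix exists, then there is one that also satisfies
\begin{enumerate}[label=\textup{(A5)}]
\item $(\Gamma/u)_T\equiv\Gamma_T$ whenever $u<\min T$.
\end{enumerate}
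\end{lemma}

\begin{proof}
Let $\Gamma^{(s)}$ be the restriction of $\Gamma/\{-s,\ldots,-1\}$ to the
positive rationals, which are order-isomorphic to $\Q$. It is admissible.
Indeed, (A1) and (A2) follow by clearing denominators, (A3) is immediate,
and (A4) holds with $\kappa+s$ by \eqref{eq:schur}.

Let $\mathfrak p_{s,m}$ be the prime ideal of relations among the entries of
an $m\times m$ principal submatrix of $\Gamma^{(s)}$. By (A2), these ideals
increase with $s$. For each $m$ they therefore stabilize at an ideal
$\mathfrak p_{\infty,m}$. We show that one value of $s$ works for all $m$.

Order the matrix positions lexicographically. Call $(m,i,j)$
\emph{$s$-dependent} if, modulo $\mathfrak p_{s,m}$, entry $(i,j)$ is
algebraic over the earlier entries. The dimension of $\mathfrak p_{s,m}$ is
the number of other positions. Encode a triple by the order relation between
$i$ and $j$ and by the numbers of indices before, between, and after them. By
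(A1), increasing any of these numbers preserves $s$-dependence. By Dickson's
lemma, there are finitely many minimal $\infty$-dependent triples. Choose $s$
so large that all of them are $s$-dependent. Then every $\infty$-dependent
triple is $s$-dependent, so
$\dim\mathfrak p_{s,m}\le\dim\mathfrak p_{\infty,m}$ for all $m$. As these
primes are nested, they are equal. In particular,
$\mathfrak p_{s,m}=\mathfrak p_{s+1,m}$ for all $m$. By (A1) for $\Gamma$,
this is (A5) for $\Gamma^{(s)}$.
\end{proof}

Assume (A1)--(A5). Fix a nonempty finite set $L$, and let $J$ be the set of
rationals greater than $\max L$. For $r\in J$, let $x_r$ be the vector of
the $m=2|L|$ entries $\Gamma_{rl}$ and $\Gamma_{lr}$ with $l\in L$. Put
$\Gamma^j=\Gamma$ if the $j$th coordinate is of the first kind, and
$\Gamma^j=\Gamma^\top$ otherwise. For $u<r$ in $J$, the corresponding vector
$x'_r$ in $\Gamma/u$ has coordinates
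\begin{equation}
  x'_{r,j}=x_{r,j}-\Gamma^j_{ru}\,x_{u,j}/\Gamma_{uu}.
  \label{eq:pivot}
\end{equation}

Let $B$ be the perfect closure of $\F_p(\Gamma_J)$. For $I\subseteq J$, put
$x_I=(x_r)_{r\in I}$ and $K_I=B(x_I)$, and write $K=K_J$. By (A1), every
order automorphism of $J$ induces an automorphism of $K$ that preserves $B$.
Thus $H(x_I\mid B)$ is a function $h(|I|)$. Its increments
$H(x_u\mid B,x_I)$ are nonincreasing nonnegative integers, so they settle at
a value $\alpha$. Consequently, for some integer $\beta$,
\begin{equation}
  \alpha s\le h(s)\le\alpha s+\beta,\qquad
  H(x_u\mid B,x_I)=\alpha\quad\text{for infinite }I\not\ni u.
  \label{eq:slope}
\end{equation}

\begin{lemma}
\label{lem:separable}
For $u\in J$, the extension $K/K_I$ is separable if $I=J\setminus\{u\}$ or
$I=(u,\infty)$.
\end{lemma}

\begin{proof}
Let $K'$ be generated by $x_I$ over the perfect closure of $\F_p(\Gamma_I)$.
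An order automorphism of $J$ can move any finite set into $I$ while fixing a
given finite subset of $I$. Hence an automorphism of $K$ can move finitely
many elements into $K'$ while fixing finitely many given elements of $K'$.
Applying this to the coefficients of a $p$-dependence shows that a $p$-basis
of $K'$ remains $p$-independent in $K$. Since $K_I=BK'$ and $B$ is perfect,
it is also a $p$-basis of $K_I$.
\end{proof}

The next lemma is the only place where the rank condition (A3) is used.

\begin{lemma}
\label{lem:transmission}
For every $u\in J$, we have $H\bigl(x_u\mid B,(x'_r)_{r>u}\bigr)\le\alpha$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the $K$-space of derivations of $K$. They all vanish on
the perfect field $B$. Define
\[
  \mathcal A_u=\{\partial x_u:\partial\in\mathcal D,\
                  \partial x_r=0\text{ for all }r\ne u\},\qquad
  \mathcal D_0=\{\partial\in\mathcal D:
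                  \partial x_r\in\mathcal A_r\text{ for all }r\}.
\]
Lemma~\ref{lem:separable} and \eqref{eq:slope} give
$\dim\mathcal A_u=\alpha$. For finite $I$, the tuples $\partial x_I$ form a
space of dimension at most $h(|I|)$ that contains
$\bigoplus_{r\in I}\mathcal A_r$. Therefore
\begin{equation}
  \dim\mathcal D/\mathcal D_0\le\beta.
  \label{eq:beta}
\end{equation}

Suppose that the lemma fails. By symmetry, it fails for every $u$. Let
$\mathcal C_u$ consist of those $c\in K^m$ for which some
$\partial\in\mathcal D$ satisfies
\begin{equation}
  \partial x_{r,j}=\Gamma^j_{ru}c_j
  \qquad\text{for all }r\ge u\text{ and all }j.
  \label{eq:column}
\end{equation}
We claim that $\dim\mathcal C_u>\alpha$. The derivations
$K_{[u,\infty)}\to K$ that annihilate all $x'_r$ form a space of dimension
greater than $\alpha$. By \eqref{eq:pivot}, each is determined by
$c=\partial x_u/\Gamma_{uu}$ and satisfies \eqref{eq:column}. It remains to
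extend such a derivation to $K$. Its restriction to $K_{(u,\infty)}$ extends
by Lemma~\ref{lem:separable}. After subtracting this extension, we have a
derivation of $K_{[u,\infty)}$ over $K_{(u,\infty)}$. By separability, these
form a space of dimension $\alpha$, so all of them are restrictions of the
derivations defining $\mathcal A_u$. This proves the claim.

The dimension of a subspace of $K^m$ is the number of indices that occur as
the first nonzero coordinate of one of its vectors. Hence some index $j$
occurs for $\mathcal C_u$ but not for $\mathcal A_u$. By symmetry, the same
$j$ works for all $u$. Choose $\partial_u$ satisfying \eqref{eq:column} with
$c_1=\cdots=c_{j-1}=0$ and $c_j=1$. For each $r$, choose a linear form
$\varphi_r$ on $K^m$ that vanishes on $\mathcal A_r$ and equals the $j$th
coordinate on vectors whose earlier coordinates vanish. Then
\[
  \Gamma^j_{ru}=\varphi_r(\partial_ux_r)\qquad(r\ge u).
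\]
The right side depends only on $\partial_u$ modulo $\mathcal D_0$. By
\eqref{eq:beta}, there are $u\in J$, a finite set $P\subseteq J$ preceding
$u$, and a vector $\lambda$ such that
\begin{equation}
  \Gamma^j_{ru}=\Gamma^j_{r,P}\,\lambda\qquad\text{for all }r\ge u.
  \label{eq:dependence}
\end{equation}

For finite $R$ following $P$, the dimension of $\ker\Gamma^j_{R,P}$ depends
only on $|R|$. Choose $R$ following $u$ so large that adding row $u$ does not
change this kernel. The kernel is then contained in
$\ker(\Gamma^j/u)_{R,P}$. By \eqref{eq:dependence}, the latter also contains
$\lambda$. The former does not, because
$\Gamma^j_{u,P}\lambda=\Gamma_{uu}\ne0$. This contradicts (A3).
\end{proof}

\begin{lemma}
\label{lem:invariance}
For all disjoint finite sets $T,U$, we have $(\Gamma/U)_T\equiv\Gamma_T$.
\end{lemma}

\begin{proof}
By \eqref{eq:schur} and induction, it suffices to treat $U=\{u\}$. Enlarging
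$T$, write $T=L\cup R$, where $L$ precedes $u$, $R$ follows $u$, and both are
nonempty. Put $y=(\Gamma_L,x_R)$ and $y'=((\Gamma/u)_L,x'_R)$. By
Lemma~\ref{lem:transmission}, we can enlarge $R$ so that
$H(x_u\mid B,y')\le\alpha$.

On the other hand, $H(\Gamma_L,x_I\mid B)$ depends only on $|I|$, has
nonincreasing increments, and is at least $\alpha|I|$. Thus all its
increments are at least $\alpha$, and $H(x_u\mid B,y)\ge\alpha$. Since
$B(y,x_u)=B(y',x_u)$, we obtain $H(y'\mid B)\ge H(y\mid B)$.

Choose a finite set $R'$ with $R\subseteq R'\subseteq J$ and
$H(y\mid\Gamma_{R'})=H(y\mid B)$. By (A1), we may move the elements of $R'$
that precede $\min R$ into the interval $(u,\min R)$. The entries of
$(\Gamma/u)_{R'}$ lie in $B$, so (A5) gives
\[
  H\bigl(y',(\Gamma/u)_{R'}\bigr)
  \ge H(\Gamma_{R'})+H(y'\mid B)
  \ge H(\Gamma_{R'})+H(y\mid B)
  =H(y,\Gamma_{R'}).
\]
Together with (A2), this shows that
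$(y',(\Gamma/u)_{R'})\equiv(y,\Gamma_{R'})$. These tuples contain
$(\Gamma/u)_T$ and $\Gamma_T$ in corresponding positions.
\end{proof}

\subsection{Forcing a Large Corank}

\begin{lemma}
\label{lem:lines}
For all $r,\delta\ge0$ there is $N(r,\delta)$ with the following property.
Let $|T|\ge N(r,\delta)$, and let $\Lambda$ be a vector space of dimension at
least $|T|-\delta$ with linear maps $v\mapsto v_t\in\Omega^2$ for $t\in T$.
Then there are one-dimensional subspaces $\ell_t\subseteq\Omega^2$ such that
$\{v:v_t\in\ell_t\text{ for all }t\}$ has dimension at least $r$.
\end{lemma}

\begin{proof}
The case $r=0$ is trivial. Otherwise put $s=N(r-1,\delta+1)$ and
$N(r,\delta)=2s+\delta+1$. Choose $T'\subseteq T$ of size $s$. Some $v\ne0$
has $v_t=0$ for all $t\in T'$. For $t\notin T'$, choose $\ell_t$ containing
$v_t$. These conditions define a subspace of dimension at least $s-\delta$
that contains $v$. Apply induction on $T'$ to a complement of $v$ in this
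subspace, and then add $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Otherwise Lemmas~\ref{lem:limit} and~\ref{lem:saturation} give a matrix
satisfying (A1)--(A5). Apply Lemma~\ref{lem:lines} with $r=\kappa+1$,
$\delta=0$, $\Lambda=\Omega^T$, and the maps $\eta\mapsto(\xi_t,\eta_t)$,
where $\xi=(\Gamma_T)^{-1}\eta$. Let $U$ be the set of indices whose line is
$\eta_t=0$. On $T'=T\setminus U$, each line has an equation
$\xi_t+y_t\eta_t=0$. By \eqref{eq:schur},
\[
  \corank\Bigl(\bigl((\Gamma/U)_{T'}\bigr)^{-1}+\diag(y_t)\Bigr)>\kappa.
\]
By quantifier elimination, the existence of such $y_t$ depends only on the
polynomial relations of $(\Gamma/U)_{T'}$. By Lemma~\ref{lem:invariance},
they also exist for $\Gamma_{T'}$. This contradicts (A4).
\end{proof}

\section{Potentials and Circulations}
\label{sec:basic}

We now handle the systems in Theorem~\ref{thm:seymour}(i).

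\begin{proposition}
\label{prop:basic}
Let $E$ be a system without a separation, with $|E|\ge12$ and bounds in
$[-d,d]$. Let $f$ be a sum of tame functions on sockets. Let $Q$ be a sum of
$\F_p$-valued functions, each depending on the states of at most $d$ sockets.
All summands are given by tables. With high probability and in
pseudopolynomial time, one can find a feasible point that minimizes $f$
subject to $Q\ne0$, or report that there is none. If all the tame functions
are zero, this can be done in deterministic polynomial time.
\end{proposition}

\subsection{Potentials}

\begin{proof}[Proof of Proposition~\ref{prop:basic} for potentials]
Fix the potential of one vertex at zero. The feasible potentials $\pi$ have
entries of absolute value at most $d|E|$, and they are closed under the
coordinatewise minimum $\wedge$ and maximum $\vee$. Extend the tame functions
to all states. A triangle of $E$ is a triangle of the graph, and on it the
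inequalities \eqref{eq:rhombus} say that
\[
  g(\pi)+g(\pi+\one_u+\one_v)\le g(\pi+\one_u)+g(\pi+\one_v)
  \qquad(u\ne v).
\]
The same holds for a convex function on one arc. Hence $f$ is submodular.
Add a small linear function of polynomial bit length that breaks all ties
and preserves all strict inequalities.

Let $\pi^*$ be the optimum subject to $Q\ne0$. Each summand of $Q$ depends on
at most $3d$ vertices. For each set $U$ of at most $3d$ vertices, let $\pi_U$
be the cheapest feasible potential that is at most $\pi^*$ and agrees with it
on $U$. We claim that $\pi_U=\pi^*$ for some $U$.

Suppose not. For every feasible $\pi\le\pi^*$, the choice of $\pi_U$ gives
$f(\pi\vee\pi_U)\ge f(\pi_U)$, and hence $f(\pi\wedge\pi_U)\le f(\pi)$. For a
family $\mathcal U$ of these sets, put
$\pi_{\mathcal U}=\pi^*\wedge\bigwedge_{U\in\mathcal U}\pi_U$. If
$\mathcal U$ is nonempty, then $\pi_{\mathcal U}$ is cheaper than $\pi^*$,
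so $Q(\pi_{\mathcal U})=0$. However,
\[
  \sum_{\mathcal U}(-1)^{|\mathcal U|}Q(\pi_{\mathcal U})=0,
\]
since a summand of $Q$ depending only on $U$ is unaffected by adding $U$ to
$\mathcal U$. Thus $Q(\pi^*)=0$, a contradiction.

The same argument applies to the potentials above $\pi^*$. Let $U^*$ be the
union of the two resulting sets. Every feasible $\pi$ that agrees with
$\pi^*$ on $U^*$ satisfies
\[
  f(\pi)\ge f(\pi\wedge\pi^*)+f(\pi\vee\pi^*)-f(\pi^*)\ge f(\pi^*).
\]
We therefore enumerate all assignments to at most $6d$ vertices, minimize $f$
for each, and return the cheapest result with $Q\ne0$. Encoding $\pi$ by the
set $\{(v,i):\pi(v)\ge i\}$ makes each step a submodular minimization over a
lattice of sets, which takes polynomial time~\cite[Chapter~10]{GLS88}.
\end{proof}

\subsection{Circulations}

To use matchings for optimization, we need linear costs. The following
network realizes any tame function on a triangle.

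\begin{lemma}
\label{lem:grid}
Let $g\colon\{0,\ldots,N\}^2\to\Z$ satisfy \eqref{eq:rhombus}. There is a
network with $O(N^2)$ unit-capacity arcs, sources $s_1,s_2$, and a sink $t$,
in which the minimum cost of sending $I$ units from $s_1$ and $J$ units from
$s_2$ is $g(I,J)-g(0,0)$, for all $0\le I,J\le N$.
\end{lemma}

\begin{proof}
Put $a(i,j)=g(i,j)-g(i-1,j)$ and $b(i,j)=g(i,j)-g(i,j-1)$, and let
\[
  \delta(i,j)=a(i,j)-a(i,j-1)=b(i,j)-b(i-1,j).
\]
The inequalities \eqref{eq:rhombus} become
\begin{equation}
  \delta(i,j)\ge0,\qquad a(i,j)\le a(i+1,j-1),\qquad b(i,j)\le b(i-1,j+1).
  \label{eq:interlace}
\end{equation}
In particular, $a$ and $b$ are nondecreasing in both arguments.

Each position $(i,j)\in\{1,\ldots,N\}^2$ has an entry and an exit, joined by
two arcs of costs $0$ and $\delta(i,j)$. Its exit has arcs of cost zero to
the entries of $(i,j+1)$ and $(i+1,j)$, where arcs leaving the grid go to
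$t$. Join $s_1$ to the entry of $(i,1)$ at cost $a(i,0)$, and $s_2$ to the
entry of $(1,j)$ at cost $b(0,j)$. The flow that runs straight along the
first $I$ rows and the first $J$ columns costs $g(I,J)-g(0,0)$.

This flow is optimal for $I=0$, since it pays only for the $J$ cheapest arcs
from $s_2$. Assume that it is optimal for $(I,J)$ with $I<N$. By the
successive shortest path theorem, it suffices to show that every simple
residual path from $s_1$ to $t$ costs at least $a(I+1,J)$.

Label the entry and exit of $(i,j)$ by $a(i,j-1)$ and $a(i,j)$, and label
$s_1$ by zero. By \eqref{eq:interlace}, every residual arc on $s_1$ and the
first $J$ columns costs at least the increase in label. A path can leave this
part of the network in two ways.

It may leave along a row $i>I$, having paid at least
$a(i,J)\ge a(I+1,J)$. Afterwards it meets only unused arcs, of nonnegative
cost. By symmetry, a path from $s_2$ to $t$ that avoids $s_1$ exists only if
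$J<N$, and it costs at least $b(I,J+1)$.

Otherwise the path goes to $s_2$. It then leaves the entry of some position
$(I+1,j)$ with $j\le J$ upwards, having paid at least $a(I+1,j-1)$. From
there it stays in the saturated $I\times J$ rectangle until it reaches $s_2$.
The symmetric labels, defined by $b$, show that this portion costs at least
$-b(I,j)$. The cost so far is at least $g(I+1,j-1)-g(I,j)$, which is
nonincreasing in $j$ by \eqref{eq:interlace}. The total cost is therefore at
least
\[
  g(I+1,J)-g(I,J+1)+b(I,J+1)=a(I+1,J).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basic} for circulations]
A triangle of $E$ is a minimal cut with three arcs. If both shores contained
an arc, then the cut and the arcs of the shore with fewer arcs would form one
side of a partition with at least four arcs on each side. The sides interact
only through the flows on the cut, so this would be a separation. Thus every
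triangle consists of the arcs at a vertex of degree three.

Add up the tame functions on each such vertex, and replace the vertex by the
network of Lemma~\ref{lem:grid} with $N=2d$. Attach its three arcs to
$s_1,s_2,t$. Supplies of $d$ at each source and a demand of $2d$ at $t$ shift
the states into $\{0,\ldots,2d\}^2$. Replace each original arc $e$ by a fixed
flow $l(e)$ and $u(e)-l(e)$ parallel unit arcs, whose costs are the
increments of its convex cost function. For given flows $x$ on the original
arcs, the minimum cost in the new network is $f(x)$ plus a constant. Moreover,
$Q$ is a polynomial of degree at most $6d^2$ in the flows on the unit arcs.

Assign a unit arc to its head if it carries flow, and to its tail otherwise.
Flow conservation says exactly that each node $v$ receives a prescribed
number $n_v$ of arcs. If some $n_v$ is negative, there is no flow. Otherwise
the flows are the images of the perfect matchings between the unit arcs and
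$n_v$ copies of each node $v$. The flow on an arc is a linear function of the
edge indicators, so Proposition~\ref{prop:matching} applies. When the costs
are zero, part~(a) suffices.
\end{proof}

\section{General Totally Unimodular Systems}
\label{sec:decomposition}

\subsection{Instances and Outcomes}

Fix $c\in\Z^n$, and call $c^\top y$ the cost of $y$. An \emph{instance}
consists of a system $E$, bounds in $[-d,d]$, and a family of sockets,
possibly with repetitions. Each socket $S$ has a nonempty list
$Y_S(\sigma)\subseteq\Z^n$ for every state $\sigma$ within the bounds. We
require the minimum cost $f_S(\sigma)$ in this list to be a tame function of
$\sigma$. An \emph{outcome} of a feasible point $x$ is a vector
\[
  \sum_Sy_S,\qquad y_S\in Y_S(x|_S).
\]

A set $Y$ \emph{represents} a vector $y$ if, for every integer-valued
polynomial $q$ of degree at most $d$ with $q(y)\not\equiv0\pmod p$, some
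$y'\in Y$ satisfies $q(y')\not\equiv0\pmod p$ and $c^\top y'\le c^\top y$. To
\emph{solve} an instance is to find a set of outcomes that represents every
outcome of every short feasible point.

Any list can be \emph{pruned} to at most $\binom{n+d}{d}$ vectors without
changing what it represents. Scan it in order of increasing cost, and keep
$y$ if the vector of values of the basis polynomials at $y$ is independent,
modulo $p$, of those already kept.

In this section, \emph{efficiently} means in deterministic polynomial time if
$c=0$, and with high probability in pseudopolynomial time otherwise.

\begin{lemma}
\label{lem:leaf}
An instance with $|E|\le11$ or without a separation can be solved
efficiently.
\end{lemma}

\begin{proof}
Choose a cheapest vector in each list as its default. Suppose that $q$ is
nonzero modulo $p$ at an outcome of $x$. By \eqref{eq:newton}, we can return
all but at most $d$ sockets to their defaults while keeping $q$ nonzero. This
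does not increase the cost. Enumerate the exceptional sockets, their states,
and their vectors, and enforce the states by tightening the bounds. It
suffices to treat each choice separately and take the union of the results.

For one choice, each feasible point $x$ has a single outcome $y(x)$, whose
cost is $\sum_Sf_S(x|_S)$ plus a constant. By \eqref{eq:newton}, $q(y(x))$ is
a sum of polynomially many functions, each depending on at most $d$ sockets.
Thus, for any given $q$, we can find a cheapest such outcome at which $q$ is
nonzero. We use Proposition~\ref{prop:basic}, or enumeration if $|E|\le11$.

Start with $Y=\emptyset$. Compute a basis of the polynomials that vanish on
$Y$ modulo $p$, apply this procedure to each, and add the cheapest result to
$Y$. Stop when there is no result. There are at most $\binom{n+d}{d}$
additions. Now suppose that $q(y(x))\not\equiv0$. While $q$ vanishes on $Y$,
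some basis polynomial is nonzero at $y(x)$, so the next addition exists and
costs at most $c^\top y(x)$. Hence the final set represents $y(x)$.
\end{proof}

\subsection{The Recursion}

Let $A,B,Z$ be as in Theorem~\ref{thm:seymour}(ii), with $|B|\le|A|$. Put
$E_A=A\cup Z$ and $E_B=B\cup Z$. The points of $E$ correspond to the pairs
of points of $E_A$ and $E_B$ that agree on $Z$.

\begin{lemma}
\label{lem:restriction}
Every socket of $E$ is contained in $E_A$ or in $E_B$. Every short point of
$E$ restricts to short points of $E_A$ and $E_B$.
\end{lemma}

\begin{proof}
Suppose that a triangle has two vectors on one side and one on the other.
The latter lies in $\spn Z$. A system of rank $k\le2$ has at most $2^k-1$
vectors, so this vector belongs to $Z$. This proves the first assertion.

Let $x$ be elementary, and let $A_0,B_0$ be its zeros in $A,B$. Expressing
$Z$ in a basis that consists of zeros of $x$ and one further vector shows
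that $x$ takes values in $\{0,\pm1\}$ on $Z$. Since
$\ker x=\spn A_0+\spn B_0$,
\[
  \ker x\cap\spn A=\spn A_0+(\spn B_0\cap\spn Z).
\]
The last intersection is spanned by vectors of $Z$. This is clear unless $Z$
is a triangle and the intersection is a line. In that case the images of $Z$
modulo $\spn B_0$ span a line, and by unimodularity the nonzero images agree
up to sign. The relation $z_1\pm z_2\pm z_3=0$ then forces one image to be
zero. Thus the restriction of $x$ to $E_A$ is elementary or zero. The same
holds for $E_B$, and summing proves the second assertion.
\end{proof}

\begin{proposition}
\label{prop:recursion}
Every instance can be solved efficiently.
\end{proposition}

\begin{proof}
If Lemma~\ref{lem:leaf} does not apply, find $A,B,Z$ as above. Assign each
socket to one of $E_A,E_B$ that contains it. Old vectors keep their bounds,
and new vectors of $Z$ receive the bounds $[-d,d]$.
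\begin{enumerate}
\item For each state $\sigma$ of $Z$ that extends to a feasible point of
$E_B$, recursively solve the instance on $E_B$ with $Z$ fixed to $\sigma$.
Add a cheapest outcome of this instance, found by Lemma~\ref{lem:marginal},
and prune. Call the result $Y_Z(\sigma)$. If there is no such state, return
the empty set.
\item Tighten the bounds on $Z$ to describe exactly these states. Add $Z$,
with the lists $Y_Z(\sigma)$, as a socket of $E_A$. Recursively solve this
instance and return the result.
\end{enumerate}
Lemma~\ref{lem:marginal} shows that the bounds in the second step exist and
that $f_Z$ is tame. Every returned vector is an outcome of the original
instance, because points that agree on $Z$ can be glued.

Let $y$ be an outcome of a short feasible point $x$, and suppose that
$q(y)\not\equiv0$. Write $y=y_A+y_B$ according to the assignment of the
sockets. By Lemma~\ref{lem:restriction}, both restrictions of $x$ are short.
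In particular, $\sigma=x|_Z$ has entries in $[-d,d]$. Applying the first step
to the polynomial $q(y_A+\cdot\,)$ gives $y'_B\in Y_Z(\sigma)$ with
$q(y_A+y'_B)\not\equiv0$ and $c^\top y'_B\le c^\top y_B$. The vector
$y_A+y'_B$ is an outcome of a short feasible point in the second step, so it
is represented. Hence $y$ is represented.

For the running time, put $m=|E|\ge12$ and $b=|B|\le m/2$. Since $b\ge2^k$
and $|Z|=2^k-1$,
\[
  |E_A|\le m-b/4,\qquad |E_B|\le b+3\le\min\{4b,\,3m/4\}.
\]
The first step makes at most $C=(2d+1)^2$ calls. Choose a constant $\gamma$
with $16C(3/4)^{\gamma-1}\le1$. Then
\[
  |E_A|^\gamma+C|E_B|^\gamma
  \le(m-b/4)m^{\gamma-1}+4Cb(3m/4)^{\gamma-1}\le m^\gamma.
\]
The recursion therefore has at most $m^\gamma$ leaves and depth at most $m$.
Each level adds at most one socket, and all new lists are pruned. Every
stored vector is a sum of at most one vector from each original socket. Thus
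each call is efficient. In the randomized case, repetition makes the total
error probability small.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorems~\ref{thm:feasible} and~\ref{thm:optimal}]
For Theorem~\ref{thm:feasible}, take $c=0$. Solve the linear program
$\min\{c^\top x:Tx\le b\}$, and stop if it is infeasible. If it is unbounded,
then \eqref{eq:problem} is infeasible or unbounded, since $q$ is periodic
modulo $p$. The case $c=0$ decides which. Otherwise take an integral optimum,
and translate it to the origin.

Let $E$ consist of the unit vectors and the nonzero rows of $T$, up to sign.
This is a system whose points are the vectors in $\Z^n$, and $Tx\le b$ gives
bounds on it. Write an optimal solution of \eqref{eq:problem} as a conformal
sum of elementary points. Every partial sum satisfies $Tx\le b$. In
particular, each summand has nonnegative cost. By \eqref{eq:newton}, some sum
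of at most $d$ summands is also an optimal solution. Thus, if a solution
exists, there is a short optimal one.

Intersect all bounds with $[-d,d]$. Make each unit vector $e_i$ a socket
whose list at state $\sigma$ is $\{\sigma e_i\}$. The only outcome of a point
$x$ is then $x$ itself. Solve this instance by
Proposition~\ref{prop:recursion}, and return a cheapest listed vector at
which $q$ is nonzero modulo $p$. If there is none, report infeasibility.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ip}]
Let $A_0$ be a nonsingular $n\times n$ submatrix of $A$. The matrix
$T=AA_0^{-1}$ contains the identity and has all maximal minors in
$\{0,\pm1\}$, so it is totally unimodular. The substitution $y=A_0x$ gives
\[
  Ty\le b,\qquad y\in A_0\Z^n.
\]
Let $\Delta$ be a power of $p$. The Smith normal form of $A_0$ expresses the
second condition, for $y\in\Z^n$, as congruences
$g_i^\top y\equiv0\pmod{m_i}$ with $\prod_im_i=\Delta$. By Lucas's theorem
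and periodicity, $\binom{s-1}{m_i-1}$ is nonzero modulo $p$ exactly when
$m_i$ divides the integer $s$. The congruences therefore hold exactly when
\[
  q(y)=\prod_i\binom{g_i^\top y-1}{m_i-1}\not\equiv0\pmod p.
\]
This polynomial is integer-valued and has degree
$\sum_i(m_i-1)\le\Delta-1$. Theorem~\ref{thm:feasible} gives the first
assertion. By Cramer's rule, the entries of $\Delta c^\top A_0^{-1}$ are, up
to sign, maximal minors of $A$ with $c^\top$ appended.
Theorem~\ref{thm:optimal} with this objective gives the second.
\end{proof}

\begin{thebibliography}{NNSZ23}
\small
\bibitem[ACG+26]{ACG26}
A.~Aravind, A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, and C.~Saha.
Learning read-once determinants and the principal minor assignment problem.
arXiv:2603.04255, 2026.

\bibitem[AWZ17]{AWZ17}
S.~Artmann, R.~Weismantel, and R.~Zenklusen.
A strongly polynomial algorithm for bimodular integer linear programming.
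In \emph{STOC}, 2017.

\bibitem[BCKN15]{BCKN15}
H.~L. Bodlaender, M.~Cygan, S.~Kratsch, and J.~Nederlof.
Deterministic single exponential time algorithms for connectivity problems
parameterized by treewidth. \emph{Inform. and Comput.}, 243, 2015.

\bibitem[BHK22]{BHK22}
A.~Bj\"orklund, T.~Husfeldt, and P.~Kaski.
The shortest even cycle problem is tractable.
In \emph{STOC}, 2022. arXiv:2111.02992.

\bibitem[Bry75]{Bry75}
T.~Brylawski. Modular constructions for combinatorial geometries.
\emph{Trans. Amer. Math. Soc.}, 203, 1975.

\bibitem[CCL+26]{CCL26}
B.~Chen, B.~Cui, H.~Li, X.~Miao, and H.~Wang.
Fast odd-permutation sums in characteristic two and shortest even directed
cycles. arXiv:2609.12021, 2026.

\bibitem[DK05]{DK05}
V.~I. Danilov and G.~A. Koshevoy.
Arrays and the combinatorics of Young tableaux.
\emph{Russian Math. Surveys}, 60, 2005.

\bibitem[Gee99]{Gee99}
J.~F. Geelen. Maximum rank matrix completion.
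\emph{Linear Algebra Appl.}, 288, 1999.

\bibitem[GLS88]{GLS88}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[HS12]{HS12}
C.~J. Hillar and S.~Sullivant.
Finite Gr\"obner bases in infinite dimensional polynomial rings and
applications. \emph{Adv. Math.}, 229, 2012.

\bibitem[Mat86]{Mat86}
H.~Matsumura. \emph{Commutative Ring Theory}.
Cambridge University Press, 1986.

\bibitem[McC04]{McC04}
W.~McCuaig. P\'olya's permanent problem.
\emph{Electron. J. Combin.}, 11:R79, 2004.

\bibitem[Mur03]{Mur03}
K.~Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.

\bibitem[MVV87]{MVV87}
K.~Mulmuley, U.~V. Vazirani, and V.~V. Vazirani.
Matching is as easy as matrix inversion. \emph{Combinatorica}, 7, 1987.

\bibitem[NNSZ23]{NNSZ23}
M.~N\"agele, C.~N\"obel, R.~Santiago, and R.~Zenklusen.
Advances on strictly $\Delta$-modular IPs. In \emph{IPCO}, 2023.

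\bibitem[NSZ19]{NSZ19}
M.~N\"agele, B.~Sudakov, and R.~Zenklusen.
Submodular minimization under congruency constraints.
\emph{Combinatorica}, 39, 2019.

\bibitem[NSZ22]{NSZ22}
M.~N\"agele, R.~Santiago, and R.~Zenklusen.
Congruency-constrained TU problems beyond the bimodular case.
In \emph{SODA}, 2022.

\bibitem[Oxl11]{Oxl11}
J.~Oxley. \emph{Matroid Theory}, second edition.
Oxford University Press, 2011.

\bibitem[PS26]{PS26}
P.~Pant and R.~Singh. Pfaffian recognition is in $\mathsf{coRP}$.
arXiv:2610.29817, 2026.

\bibitem[RST99]{RST99}
N.~Robertson, P.~D. Seymour, and R.~Thomas.
Permanents, Pfaffian orientations, and even directed circuits.
\emph{Ann. of Math.}, 150, 1999.

\bibitem[Sch86]{Sch86}
A.~Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.

\bibitem[Sey80]{Sey80}
P.~D. Seymour. Decomposition of regular matroids.
\emph{J. Combin. Theory Ser. B}, 28, 1980.
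\end{thebibliography}

\end{document}
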